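# The deficiency index conjecture, with a sharp growth threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every pair of deficiency indices allowed by the classical inequalities is attained by a symmetric ordinary differential expression on the half-line, in every order N ≥ 2. Expressions $D^N+uD+Du+V$ with entire coefficients suffice. We also determine exactly which monotone growth bounds on the coefficients permit this. The results hold for matrix potentials, and in particular for matrix Schrödinger operators.

## 1. Introduction

Let ℓ be a formally symmetric differential expression of order N ≥ 2 on [0,∞), with smooth coefficients and nonvanishing leading coefficient. Its deficiency indices $n_\pm$ are the numbers of linearly independent $L^2$ solutions of $\ell y=\pm iy$. After replacing ℓ by −ℓ if necessary, the classical restrictions are

$$\lceil N/2\rceil\le n_+\le N,\qquad \lfloor N/2\rfloor\le n_-\le N,\qquad n_+=N\iff n_-=N. \tag{1}$$

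The *deficiency index conjecture* asserts that every pair satisfying (1) occurs. See [4, 14] for the problem and its history.

### Previous results

- Glazman [6] realized all equal pairs in even order, with real coefficients.
- McLeod [10] found a fourth-order expression whose indices are 2 and 3.
- Kogan and Rofe-Beketov [8] obtained $|n_+-n_-|=1$ in every order N ≥ 3.
- Gilbert [5] showed that any given difference $|n_+-n_-|$ occurs in some sufficiently high order.

Dyukarev [3] solved the analogous problem for block Jacobi matrices. Lesch and Malamud [9] gave criteria for intermediate indices of first-order systems. To my knowledge, the conjecture for differential expressions has remained open.

### Results

Put $D=-i\,d/dx$. In $L^2([0,\infty);\mathbb C^m)$ consider

$$\ell y=D^Ny+u\,Dy+D(uy)+Vy, \tag{2}$$

where u is a smooth real function and V is a smooth Hermitian m×m matrix function. When N = 2 we always take u = 0.

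Set $p=m\lceil N/2\rceil$ and $q=m\lfloor N/2\rfloor$. Call a pair $(n_+,n_-)$ *admissible* if either

$$p\le n_+<mN\ \text{ and }\ q\le n_-<mN,\qquad\text{or}\qquad n_+=n_-=mN .$$

For m = 1 this is (1). The indices of (2) are always admissible (see §2).

**Theorem 1.** *Let N ≥ 2 and m ≥ 1. Let $h:[0,\infty)\to(0,\infty)$ be continuous and nondecreasing, and consider the bounds*

$$|u(x)|\le h(x),\qquad \|V(x)\|\le h(x)^{N/(N-1)}. \tag{3}$$

*(a) If $\int_0^\infty dx/h<\infty$, then every admissible pair is the pair of deficiency indices of an expression (2) satisfying (3). The coefficients can be taken to be restrictions of entire functions. If N is even, and either m ≥ 2 or $n_+=n_-$, one can also take u = 0.*

*(b) If $\int_0^\infty dx/h=\infty$, then every expression (2) satisfying (3) has indices (p,q).*

**Corollary 2.** *The deficiency index conjecture is true. In particular, a difference $|n_+-n_-|=k\ge1$ occurs for a scalar expression of order N ≥ 2 if and only if N ≥ 2k+1.*

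**Corollary 3.** *The deficiency indices of the operators $-y''+Vy$ on [0,∞), with V Hermitian of size m, are exactly the pairs in $\{m,\dots,2m-1\}^2\cup\{(2m,2m)\}$.*

Part (a) and the corollaries are the new results. Part (b) is a limit-point criterion of classical type (compare [7]). It is proved here to show that (a) is sharp: as soon as h permits one nonminimal pair, it permits all of them.

### Method

Our method has a parallel in Mogilevskii's paper [11]. There the Lagrange form at the singular endpoint is expressed through a decomposing boundary triplet, whose dimensions give the deficiency indices. A constant change of frame then reduces the characteristic matrix to a uniformly strict block bordered by λ-independent entries. Mogilevskii uses this splitting to bound the spectral multiplicity of a given operator.

We prescribe an analogous splitting and build the operator around it. The Gram matrices of solutions govern the λ-derivatives of the transfer matrices. We make them uniformly positive on one subspace and summably small on its complement. The strict part then contributes nothing at infinity, and the complement becomes the space of boundary values (§2).

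To realize an arbitrary splitting by an expression (2), we prove that every transfer matrix allowed by the symmetries is attained (§3). This step uses a theorem of San Martin and Tonelli. The coefficients are then assembled from rescaled copies of finitely many pieces (§4).

## 2. A splitting criterion

Let $E_{ab}$, $0\le a,b\le N-1$, be the N×N matrix units. We identify an N×N matrix with its tensor product with $I_m$. Put

$$T=\sum_{j=0}^{N-2}E_{j,j+1},\qquad B=E_{N-2,0}+E_{N-1,1},\qquad J=\sum_{j=0}^{N-1}E_{j,N-1-j}.$$

The Hermitian involution J has signature (p,q) on $\mathbb C^{mN}$. A vector ξ is *isotropic* if $\xi^*J\xi=0$.

To a function y associate the column Y with components

$$Y_j=D^jy\quad(j\le N-2),\qquad Y_{N-1}=D^{N-1}y+uy .$$

The equation ℓy = f is equivalent to

$$Y'=iMY+i(0,\dots,0,f)^{\mathsf T},\qquad M=T-uB-E_{N-1,0}\otimes V. \tag{4}$$

The matrix JM is Hermitian and tr M = 0. Hence the transfer matrices of ℓy = 0 lie in

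$$SU(J)=\{g:\ g^*Jg=J,\ \det g=1\}\cong SU(p,q).$$

With $[y]=Y^*JY$, equation (4) gives

$$[y]'=-2\operatorname{Im}(y^*\ell y). \tag{5}$$

So for y in the maximal domain $\mathcal D$, the limit $[y](\infty)$ exists, and

$$\omega(y):=[y](0)-[y](\infty)=2\operatorname{Im}\int_0^\infty y^*\ell y .$$

In von Neumann's decomposition $y=y_0+y_++y_-$ we have $\omega(y)=2\|y_+\|^2-2\|y_-\|^2$. Therefore **$n_+$ and $n_-$ are the positive and negative indices of the form ω on $\mathcal D$.**

We recall why the indices are admissible. Functions vanishing near infinity have arbitrary Y(0), so $n_+\ge p$ and $n_-\ge q$. Let $\Phi_\pm$ be the fundamental matrices for $\ell y=\pm iy$ with $\Phi_\pm(0)=I$, and put $K_\pm=\Phi_\pm^*J\Phi_\pm$. By (5), $n_\pm=mN$ exactly when $K_\pm$ is bounded. We have $|\det K_\pm|=1$, and the identity $\Phi_+^*J\Phi_-=J$ gives $K_-=JK_+^{-1}J$. So $K_+$ is bounded if and only if $K_-$ is.

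**Proposition 4.** *Let $\Phi(x)\in SU(J)$ solve $\Phi'=iM\Phi$, and let φ be its top block row, so that the solutions of ℓy = 0 are the functions φξ. Let $\mathbb C^{mN}=\mathcal K_0\oplus\mathcal K_1$ be an orthogonal decomposition into J-invariant subspaces, and let J have signature (α,β) on $\mathcal K_0$. Assume:*

*(i) $\varphi\xi\in L^2$ for every $\xi\in\mathcal K_0$;*

*(ii) there are constants c, C > 0 and compact intervals $I_k$, with left endpoints $x_k\to\infty$, such that*

$$c|\xi|^2\le\int_{I_k}|\varphi\xi|^2\le C|\xi|^2\qquad(\xi\in\mathcal K_1).$$

*Then $n_+=p+\beta$ and $n_-=q+\alpha$.*

*Proof.* Let $\Pi_0,\Pi_1$ be the orthogonal projections onto $\mathcal K_0,\mathcal K_1$. They commute with J. For $y\in\mathcal D$ put f = ℓy and $z=\Phi^{-1}Y$. Since $\Phi^{-1}=J\Phi^*J$, equation (4) gives

$$y=\varphi z,\qquad z'=iJ\varphi^*f,\qquad [y]=z^*Jz .$$

By (i), $\Pi_0z'=iJ(\varphi\Pi_0)^*f$ is integrable. Hence the limit

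$$\Gamma y=\lim_{x\to\infty}\Pi_0z(x)$$

exists.

Write $\|\cdot\|_k$ for the norm of $L^2(I_k)$. By (i) and (ii), $\int_{I_k}\|\varphi\|^2\le C_1$ for all k. Thus $|z(x)-z(x_k)|\le C_1^{1/2}\|f\|_k$ on $I_k$, and

$$\|\varphi z(x_k)\|_k\le\|y\|_k+C_1\|f\|_k\longrightarrow0 .$$

The vectors $\Pi_0z(x_k)$ are bounded, so (i) gives $\|\varphi\Pi_0z(x_k)\|_k\to0$. It follows that $\|\varphi\Pi_1z(x_k)\|_k\to0$. By (ii), $\Pi_1z(x_k)\to0$. Evaluating $[y](\infty)$ along the sequence $x_k$, we obtain

$$\omega(y)=Y(0)^*JY(0)-(\Gamma y)^*J\,\Gamma y .$$

The map $y\mapsto(Y(0),\Gamma y)$ is onto $\mathbb C^{mN}\oplus\mathcal K_0$. Indeed, $\Gamma(\varphi\xi)=\xi$ for $\xi\in\mathcal K_0$, while functions vanishing near infinity have Γy = 0 and arbitrary Y(0). So ω has positive index p+β and negative index q+α. ∎

## 3. Every transfer matrix occurs

We work in one of three settings.

| Setting | Size and order | Coefficient u | Group G |
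|---|---|---|---|
| I | m = 1, N even | zero | $\{g\in SU(J):g\sigma=\sigma g\}$ |
| II | m = 1, N ≥ 3 | arbitrary | SU(J) |
| III | m ≥ 2, N ≥ 2 | zero for even N, arbitrary for odd N | SU(J) |

Here $\sigma\xi=\Theta\bar\xi$, with $\Theta=\operatorname{diag}((-1)^j)$.

In setting I, the antiunitary involution σ commutes with iM and anticommutes with J. Its fixed vectors are exactly the data Y(x) of real functions y, and we call them *real*. On the real vectors, $i\xi^*J\eta$ is a real symplectic form. In particular, all real vectors are isotropic, and $G\cong Sp(N,\mathbb R)$, the symplectic group of $\mathbb R^N$.

In each setting, G is a connected noncompact simple Lie group with finite centre. Let $\mathfrak g$ be its Lie algebra.

A *block* is a triple (L,u,V), with L > 0 and with coefficients that are allowed in the given setting and compactly supported in (0,L). Its *transfer matrix* is Ψ(L), where $\Psi'=iM\Psi$ and Ψ(0) = I. Blocks can be concatenated, so their transfer matrices form a semigroup $S\subset G$.

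**Theorem 5.** *In each setting, S = G.*

The proof needs three lemmas.

**Lemma 6.** *The Lie algebra $\mathfrak g$ is generated by iT, the matrices $iE_{N-1,0}\otimes P$ with $P=P^*$, and, in setting II, the matrix iB.*

*Proof.* These matrices belong to $\mathfrak g$, and $\mathfrak g\cap i\mathfrak g=0$. It therefore suffices to show that the complex Lie algebra $\mathfrak a$ they generate has complex dimension at least $\dim_{\mathbb R}\mathfrak g$.

Let $e_0,\dots,e_{N-1}$ be the standard basis of $\mathbb C^N$. Put

$$\gamma(t)=e^{tT}e_{N-1},\qquad \rho(t)=e_0^{\mathsf T}e^{-tT}.$$

The columns γ(t) span $\mathbb C^N$, the rows ρ(t) span its dual, and

$$\rho(s)\gamma(t)=\frac{(t-s)^{N-1}}{(N-1)!}.$$

Since $\mathfrak a$ is invariant under conjugation by $e^{tT}$, it contains $\gamma(t)\rho(t)\otimes P$ for every complex m×m matrix P. Taking the commutator with $\gamma(s)\rho(s)\otimes Q$ gives

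$$\gamma(t)\rho(s)\otimes PQ+(-1)^N\gamma(s)\rho(t)\otimes QP\in\mathfrak a \tag{6}$$

for s ≠ t, and then for all s, t by continuity.

*The case m ≥ 2.* Let P and Q be the m×m matrix units in positions (a,a) and (a,b), where a ≠ b. Then PQ = Q and QP = 0. By (6), $\mathfrak a$ contains X⊗Q for every N×N matrix X and every off-diagonal matrix unit Q. These matrices generate $\mathfrak{sl}_{mN}(\mathbb C)$.

*The case m = 1.* We have $\rho(t)=\gamma(t)^{\mathsf T}\Omega$, where $\Omega=J\Theta$ and $\Omega^{\mathsf T}=(-1)^{N-1}\Omega$. By (6), $\mathfrak a$ contains

$$\mathfrak k=\{X\Omega:\ X^{\mathsf T}=(-1)^NX\}.$$

This is the Lie algebra of the bilinear form Ω. It is $\mathfrak{sp}_N(\mathbb C)$ for even N and $\mathfrak{so}_N(\mathbb C)$ for odd N. This settles setting I.

In setting II, $\mathfrak a$ also contains

$$\tfrac12\big(B+[T,E_{N-1,0}]\big)=E_{N-2,0}=E_{N-2,N-1}\Omega,$$

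which is not in $\mathfrak k$. The $\mathfrak k$-module $\mathfrak{sl}_N/\mathfrak k$ is irreducible: it is the primitive exterior square for even N ≥ 4, and the traceless symmetric square for odd N. Hence $\mathfrak a=\mathfrak{sl}_N(\mathbb C)$. ∎

**Lemma 7.** *S has nonempty interior in G.*

*Proof.* We use the maximal-rank argument familiar from Krener's accessibility theorem in control theory.

A *family* is a smooth map g from an open subset of a Euclidean space to G, with values in S. Put $W(g,\theta)=g(\theta)^{-1}\operatorname{ran}dg_\theta\subset\mathfrak g$. Let $\mathfrak h$ be the span of all these spaces, and choose $W=W(g,\theta)$ of maximal dimension.

For any other family $\tilde g$, the product family $\tilde g(\tilde\theta)g(\theta)$ has the space

$$g(\theta)^{-1}W(\tilde g,\tilde\theta)\,g(\theta)+W .$$

By maximality, $g(\theta)^{-1}\mathfrak h\,g(\theta)\subset W$. Since $W\subset\mathfrak h$, comparing dimensions gives $\mathfrak h=W$.

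Multiplying families on the right by $s\in S$ shows that $s^{-1}\mathfrak hs\subset\mathfrak h$. So S lies in the normalizer of $\mathfrak h$. Differentiating along families gives $[\mathfrak h,\mathfrak h]\subset\mathfrak h$.

The blocks (L,0,0) give $iT\in\mathfrak h$. For real $\chi\in C_c^\infty(0,1)$ and $P=P^*$, differentiate the transfer matrix of the block (1,0,θχP) at θ = 0. This gives

$$\int_0^1\chi(t)\,e^{-itT}(iE_{N-1,0}\otimes P)\,e^{itT}\,dt\in\mathfrak h .$$

Let χ ≥ 0 have integral one and concentrate at 0. Then $iE_{N-1,0}\otimes P\in\mathfrak h$. In setting II, the blocks (1,θχ,0) give $iB\in\mathfrak h$ in the same way.

By Lemma 6, $W=\mathfrak h=\mathfrak g$. So g is a submersion at θ, and its image contains an open set. ∎

**Lemma 8.** *In settings I and II, let ξ and η be nonzero isotropic vectors, assumed real in setting I. Then $s\xi=\pm\eta$ for some $s\in S$.*

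*Proof.* Let $y_0,y_1$ be the solutions of $D^Ny=0$ with data ξ at 0 and η at 1, respectively. They are nonzero polynomials. So for small δ, $y_0$ has no zero in (0,δ] and $y_1$ has no zero in [1−δ,1).

Choose a smooth function y on [0,1] that equals $y_0$ near 0, equals $y_1$ near 1, and has no zero in (0,1). In setting II this is possible because $\mathbb C\setminus\{0\}$ is connected. In setting I we can choose y real, after replacing η by −η if necessary.

On (0,1) define

$$j=\sum_{a=0}^{N-1}\overline{D^ay}\;D^{N-1-a}y,\qquad u=-\frac{j}{2|y|^2},\qquad V=-\frac{D^Ny+uDy+D(uy)}{y}.$$

The function j is real. Near each endpoint it is constant by (5), and the constant is zero because ξ and η are isotropic. Thus u and V are smooth and compactly supported in (0,1). In setting I, j vanishes identically, so u = 0.

For the expression $\ell_0=D^N+uD+Du$ we have $[y]=j+2u|y|^2=0$. By (5), $\bar y\,\ell_0y$ is real. Hence V is real and (1,u,V) is a block. The function y solves its equation ℓy = 0, with Y(0) = ξ and Y(1) = η. ∎

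We use the following result of San Martin and Tonelli [12]. It is restated in [13, Theorem 2.4 and Corollaries 2.5, 2.6].

> Let G be a connected noncompact simple Lie group with finite centre, and let S ≠ G be a subsemigroup with nonempty interior. Then, for some maximal proper parabolic subgroup P, the flag manifold G/P has a nonempty S-invariant subset that is contained in an open Bruhat cell.

*Proof of Theorem 5.* Consider first settings I and II. The manifolds G/P in question are the Grassmannians of totally isotropic r-dimensional subspaces, 1 ≤ r ≤ q. In setting I these are subspaces of the real symplectic space. An open Bruhat cell has the form

$$\{W:\ W\cap W_0^{[\perp]}=0\},$$

where $W_0$ is a fixed totally isotropic r-dimensional subspace and [⊥] denotes the complement with respect to the form.

Suppose S ≠ G, and take W in an S-invariant subset of such a cell. Choose nonzero vectors $\xi\in W$ and $\eta\in W_0$. Lemma 8 gives $s\in S$ with $s\xi=\pm\eta$. Since $W_0\subset W_0^{[\perp]}$, we get $\eta\in sW\cap W_0^{[\perp]}$. So sW is outside the cell, a contradiction.

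Now consider setting III. Use scalar blocks from setting I if N is even, and from setting II if N is odd. They show that $e^{itT}\in S$ for all real t, including negative t.

Let $\chi\in C_c^\infty(0,1)$ be real with integral one, and let $P=P^*$. As δ → 0, the transfer matrices of the blocks $(\delta,0,\delta^{-1}\chi(\cdot/\delta)P)$ tend to $\exp(-iE_{N-1,0}\otimes P)$.

So the semigroup $\overline S$ contains the full one-parameter groups of all the generators in Lemma 6. Hence $\overline S=G$. For any $g\in G$, the nonempty open set $(\operatorname{int}S)^{-1}g$ therefore meets S. This gives $g\in S$. ∎

## 4. The construction

Fix an admissible pair $(n_+,n_-)$, and let $\int_0^\infty dx/h<\infty$. If m ≥ 2, use setting III. If m = 1, use setting I when N is even and $n_+=n_-$, and setting II otherwise. This covers all cases, because for m = 1 and N = 2 only equal pairs are admissible.

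This section produces smooth coefficients. They are made entire in §5.

### The splitting

Put $\alpha=n_--q$ and $\beta=n_+-p$. Admissibility says that either α < p and β < q, or (α,β) = (p,q).

Let $\mathcal K_0$ be spanned by α orthonormal eigenvectors of J with eigenvalue 1 and β orthonormal eigenvectors with eigenvalue −1. In setting I we have α = β, and we take the second group to be the σ-images of the first. Put $\mathcal K_1=\mathcal K_0^\perp$.

Either $\mathcal K_1=0$, or J is indefinite on $\mathcal K_1$. Hence $\mathcal K_1$ is spanned by isotropic unit vectors $w_1,\dots,w_d$, where d = 0 if $\mathcal K_1=0$. In setting I, $\mathcal K_1$ is σ-invariant, and we choose the $w_s$ real.

The vectors $w_s$ and $Jw_s$ are orthonormal and lie in $\mathcal K_1$. Define the Hermitian matrix $\Lambda_s$ by

$$\Lambda_sw_s=2^{N/2}w_s,\qquad \Lambda_sJw_s=2^{-N/2}Jw_s,\qquad \Lambda_s=I\ \text{ on }\{w_s,Jw_s\}^\perp .$$

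Then $\Lambda_s\in G$, and $\Lambda_s$ is the identity on $\mathcal K_0$. For ε > 0, also put

$$\Delta_\varepsilon=\operatorname{diag}\big(\varepsilon^{\,j-(N-1)/2}\big)_{j=0}^{N-1}\in G .$$

### The blocks

By Theorem 5, we can fix 2d+2 blocks with transfer matrices

$$\Lambda_1^{\pm1},\ \dots,\ \Lambda_d^{\pm1},\qquad I,\qquad \Delta_2 .$$

We name each block by its transfer matrix. Let $L_0$ be the length of the block I. Choose A > 0 such that $|u|\le A^{N-1}$ and $\|V\|\le A^N$ on all these blocks.

Let ψ be the top block row of Ψ on any one of them. A nonzero solution cannot vanish on an interval, and there are finitely many blocks. So there are constants $c_0,C_0>0$ such that, on each block,

$$c_0|\zeta|^2\le\int_0^L|\psi\zeta|^2\le C_0|\zeta|^2\qquad(\zeta\in\mathbb C^{mN}).$$

To *place a block at a with scale ε* means to use on [a, a+εL] the coefficients

$$\varepsilon^{-(N-1)}u\big((x-a)/\varepsilon\big),\qquad \varepsilon^{-N}V\big((x-a)/\varepsilon\big).$$

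This rescaling multiplies $Y_j$ by $\varepsilon^{-j}$. Hence any fundamental matrix Φ satisfies

$$\Delta_\varepsilon\Phi(a+\varepsilon t)=\Psi(t)F,\qquad F:=\Delta_\varepsilon\Phi(a).$$

We call F the *entry frame* of the placed block. The top row of this identity reads $\varphi(a+\varepsilon t)=\varepsilon^{(N-1)/2}\psi(t)F$. Therefore

$$c_0\,\varepsilon^N|F\xi|^2\le\int_a^{a+\varepsilon L}|\varphi\xi|^2\le C_0\,\varepsilon^N|F\xi|^2. \tag{7}$$

### Assembly

The function h is unbounded. For k ≥ 1 put

$$\varepsilon_k=2^{-k},\qquad t_k=\min\{x\ge0:\ h(x)\ge(2^kA)^{N-1}\}.$$

The sequence $t_k$ is nondecreasing and tends to infinity. Put $x_1=t_1$, and take the coefficients to be zero on $[0,x_1]$.

Suppose $x_k\ge t_k$ has been defined. Starting at $x_k$, place the following blocks consecutively, all with scale $\varepsilon_k$:

1. for each s = 1,…,d in turn, k copies of $\Lambda_s$ followed by k copies of $\Lambda_s^{-1}$;
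2. $r_k$ copies of I;
3. one copy of $\Delta_2$.

Let $x_{k+1}$ be the right endpoint, where $r_k\ge0$ is the least integer for which $x_{k+1}\ge t_{k+1}$. Put $I_k=[x_k,x_{k+1}]$.

Since $x_k\to\infty$, this defines smooth coefficients on [0,∞). On $I_k$ we have

$$|u|\le(2^kA)^{N-1}\le h,\qquad \|V\|\le(2^kA)^N\le h^{N/(N-1)} .$$

So (3) holds.

Minimality of $r_k$ gives $(r_k-1)\varepsilon_kL_0\le t_{k+1}-t_k$. On $[t_k,t_{k+1})$ we have $h<(2A/\varepsilon_k)^{N-1}$. Consequently

$$r_k\varepsilon_k^N\le\varepsilon_k^N+\frac{(2A)^{N-1}}{L_0}\int_{t_k}^{t_{k+1}}\frac{dx}{h(x)} .$$

The interval $I_k$ contains $2dk+r_k+1$ blocks. With $\mu_k=(2dk+r_k+1)\varepsilon_k^N$, we conclude that

$$\sum_k\mu_k<\infty. \tag{8}$$

### Verification of the criterion

Normalize Φ by $\Delta_{\varepsilon_1}\Phi(x_1)=I$. The transfer matrices of the unscaled blocks in stage k have product $\Delta_2$, and $\Delta_{\varepsilon_{k+1}}=\Delta_2^{-1}\Delta_{\varepsilon_k}$. By induction, $\Delta_{\varepsilon_k}\Phi(x_k)=I$ for every k.

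The entry frames in step 1 are therefore, for each s,

$$I,\ \Lambda_s,\ \dots,\ \Lambda_s^{k-1},\ \Lambda_s^{k},\ \Lambda_s^{k-1},\ \dots,\ \Lambda_s .$$

In steps 2 and 3 the entry frame is I.

All these frames fix each $\xi\in\mathcal K_0$. By (7), $\int_{I_k}|\varphi\xi|^2\le C_0\mu_k|\xi|^2$ for such ξ. Together with (8), this gives condition (i) of Proposition 4.

Now let $\xi\in\mathcal K_1$. Since $\|\Lambda_s^j\|^2=2^{Nj}$, inequality (7) gives

$$\int_{I_k}|\varphi\xi|^2\le C_0\Big(2d\sum_{j=0}^k2^{N(j-k)}+\mu_k\Big)|\xi|^2\le C_0(4d+\mu_k)|\xi|^2 .$$

For the lower bound, keep only the blocks with entry frames $\Lambda_s^k$:

$$\int_{I_k}|\varphi\xi|^2\ge c_0\sum_{s=1}^d2^{-Nk}|\Lambda_s^k\xi|^2\ge c_0\sum_{s=1}^d|w_s^*\xi|^2 .$$

The last form is independent of k, and it is positive definite on $\mathcal K_1$ because the $w_s$ span $\mathcal K_1$. So condition (ii) holds.

By Proposition 4, the deficiency indices are $(p+\beta,\,q+\alpha)$, which is the prescribed pair.

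## 5. Completion of the proof

**Lemma 9.** *For each R there is C = C(R,N,m) such that, whenever $|u|,\|V\|\le R$ on [0,1],*

$$\max_{[0,1]}|Y|^2\le C\int_0^1\big(|y|^2+|\ell y|^2\big)\qquad(y\in H^N(0,1)).$$

*Proof.* Otherwise there is a sequence of such expressions and functions with max|Y| = 1 and with y, ℓy → 0 in $L^2$. By (4), Y′ is bounded in $L^2$. So a subsequence of the Y converges uniformly to some Z with max|Z| = 1 and $Z_0=0$. Since uy → 0, the first N−1 rows of (4) give $Z_j'=iZ_{j+1}$ for j ≤ N−2. Thus Z = 0, a contradiction. ∎

### Entire coefficients

Carry out §4 with h/2 in place of h, and extend u and V by zero to x < 0.

Carleman's theorem [1] says that, for continuous f and positive continuous η on ℝ, there is an entire g with |f−g| < η on ℝ. If f is real, then g can be taken real on ℝ, by passing to $(g(z)+\overline{g(\bar z)})/2$.

Let δ be a positive, continuous, nonincreasing function on [0,∞). Approximating entrywise gives an entire $\tilde V$, Hermitian on ℝ, with $\|\tilde V-V\|\le\delta$ on [0,∞).

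If u = 0, put $\tilde u=0$. Otherwise choose a real entire g with $|g-u'|\le\delta(x)e^{-x}$ on [0,∞), and put

$$\tilde u(x)=u(x)-\int_x^\infty(g-u') .$$

Then $\tilde u'=g$, so $\tilde u$ extends to an entire function. Also $|\tilde u-u|\le\delta$ and $|\tilde u'-u'|\le\delta$.

Let $\tilde\ell$ be the expression with coefficients $\tilde u,\tilde V$. The difference $\tilde\ell-\ell$ has order at most one, and its coefficients are bounded by 2δ. Apply Lemma 9 to ℓ on each interval [k,k+1], noting that $Dy=Y_1$. If δ is small enough on each of these intervals, then $\tilde\ell$ satisfies (3), and

$$\|(\tilde\ell-\ell)y\|^2\le\tfrac14\big(\|y\|^2+\|\ell y\|^2\big)=\tfrac14\|(\ell\pm i)y\|^2\qquad(y\in C_c^\infty(0,\infty)).$$

Hence $\tilde\ell\pm i=(I+Q_\pm)(\ell\pm i)$ on $C_c^\infty(0,\infty)$, for some operators $Q_\pm$ on $L^2$ of norm at most 1/2. The operators $I+Q_\pm$ are invertible. So the closures of the ranges of $\tilde\ell\pm i$ and $\ell\pm i$ have equal codimension, and the deficiency indices agree. This proves Theorem 1(a). ∎

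### Proof of Theorem 1(b)

Replacing h by max(h,1) preserves the divergence of the integral, so assume h ≥ 1. Put $\varepsilon(x)=h(x)^{-1/(N-1)}\le1$.

Let $y\in\mathcal D$ and x ≥ 1, and write ε = ε(x). Rescale [x−ε, x] to [0,1]. By (3), the rescaled coefficients are bounded by 1. The rescaling multiplies [y] by $\varepsilon^{N-1}$ and ℓy by $\varepsilon^N\le1$. Lemma 9 therefore gives

$$\varepsilon^N\,\big|[y](x)\big|\le C\int_{x-\varepsilon}^x\big(|y|^2+|\ell y|^2\big).$$

On the other hand,

$$\varepsilon^N=\frac{\varepsilon}{h(x)}\ge\int_{x-\varepsilon}^x\frac{dt}{h(t+1)} .$$

Suppose $[y](\infty)\ne0$. Then $|[y](x)|\ge c>0$ for all $x\ge x_*$, for some $x_*\ge1$. Start at any $X>x_*$ and iterate $x\mapsto x-\varepsilon(x)$ until $x_*$ is passed. This takes finitely many steps, since each has length at least ε(X). Summing over the resulting intervals gives

$$c\int_{x_*}^X\frac{dt}{h(t+1)}\le C\big(\|y\|^2+\|\ell y\|^2\big).$$

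This is impossible for large X. Hence $[y](\infty)=0$ on $\mathcal D$. So $\omega(y)=Y(0)^*JY(0)$, and the indices are (p,q). ∎

### The corollaries

Take, for example, $h(x)=(1+x)^2$. The case m = 1 of Theorem 1(a) realizes every pair in (1). The largest difference that (1) allows is ⌊(N−1)/2⌋, and it allows every smaller one as well. Since (1) is necessary for all scalar expressions [2, 4, 14], Corollary 2 follows. Corollary 3 is the case N = 2. ∎
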